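\documentclass{article}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,bm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}

\title{Invertibility of randomly signed adjacency matrices for $d$-regular expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

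\begin{document}
\maketitle

\begin{abstract}
Let $\cG$ be a deterministic $d$-regular graph or directed graph on $n$ vertices, with girth at least $6\ln\ln n$ and second singular value at most $cd$, where $c$ is a small absolute constant. The degree may stay fixed as $n$ grows. Put independent random signs on the edges, and let $A$ be the signed adjacency matrix. We prove that for every odd prime $p$, the cokernel of $A$ over $\bZ_p$ has the same limiting law as that of a dense Haar matrix with the same symmetry. It follows that
\begin{align*}
\bP(\text{$A$ is invertible over $\bR$})\longrightarrow 1.
\end{align*}
Thus invertibility and Cohen--Lenstra statistics at constant degree, known for random regular graphs, hold on each individual strong expander of large girth once the signs are random. The proof combines a large deviation estimate for the supports of null vectors with an entropy argument for the Green's function modulo $p$.
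\end{abstract}

\section{Introduction}
Koml\'os \cite{Kom} proved that a large square matrix of independent random signs is invertible with high probability, and Costello, Tao and Vu \cite{CTV} proved the same for symmetric matrices. In the first model the singularity probability is exponentially small, by Kahn, Koml\'os and Szemer\'edi \cite{KKS}, and its exact exponential rate was found by Tikhomirov \cite{Tik}. Wood \cite{W1,W2} obtained an arithmetic refinement in both models: the cokernel over the $p$-adic integers has a universal limiting law, of Cohen--Lenstra type.

These questions are harder when every row has a bounded number of nonzero entries, since Littlewood--Offord estimates for a single row then give only a constant. For random $d$-regular directed graphs with fixed $d\geq3$, invertibility was proven by Huang \cite{H1}, who reduced the matrix modulo a prime and computed the expected number of null vectors. Undirected graphs and cokernels were treated by Huang \cite{H2}, M\'esz\'aros \cite{Mes}, and Nguyen and Wood \cite{NW}. Ferber, Kwan, Sah and Sawhney \cite{FKSS} later handled the $k$-core of a sparse Erd\H{o}s--R\'enyi graph. Recently He and Huang \cite{HH} proved the oriented Kesten--McKay law, and Lei \cite{Lei} gave a full asymptotic expansion for the singularity probability of random regular graphs.

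All of these models are mean-field: their law is invariant under relabeling the vertices. The proofs depend on this symmetry, which in \cite{H1} is what makes the number of null vectors computable. They leave open whether expansion of the graph can take the place of the symmetry. The basic test is to fix the graph and to randomize only the signs of its edges. This is also the matrix which carries the new eigenvalues of a random $2$-lift. Its norm was studied by Bilu and Linial \cite{BL}, and by Mohanty, O'Donnell and Paredes \cite{MOP}. Cook \cite{Cook} proved its invertibility for deterministic expanding patterns of at least polylogarithmic degree. Carlson, Chandrasekaran, Chang and Kolla \cite{CCCK} studied when some symmetric signing is invertible. Cokernels of matrices with prescribed entries were considered in \cite{KLY,Raj}, with a growing number of random entries in a typical row. To our knowledge, for bounded degree no expansion hypothesis was known to give invertibility with high probability. In this paper we prove invertibility, and determine the limiting cokernel, for all sufficiently strong expanders without small dense subgraphs.

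As in \cite{H1} we work modulo $p$, but we do not compute the expected number of null vectors. We use only that reversing the signs of a few random edges preserves the law of $A$. The cokernel after such a reversal is that of a dense matrix of bounded size, read off from the Green's function of $A$ on those edges. So it is enough to show that the Green's function is equidistributed. A second use of the same invariance shows that the Green's function keeps its law when a bilinear form in its own rows is subtracted from it. After conditioning on a bounded number of entries, the arguments of this form become nearly independent. Expansion shows that they are still random enough for the form to be equidistributed.

Several ingredients come from earlier work. The conditioning step is a version of the pinning lemma of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}; pinning was used in \cite{CEGHR} to compute ranks up to an error $o(n)$. The bilinear estimate is in the spirit of \cite{CTV}, and our count of supports is a simple case of Sapozhenko's container method \cite{Sap}. For random regular graphs, submatrices of the inverse modulo $p$ and a drift argument appear in \cite{HH}, and the entropy of related boundary matrices is used in \cite{Lei}.

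\subsection{Main results}
Let $\cG=\cG_n$ be a deterministic $d$-regular graph or directed graph on $[n]=\{1,\dots,n\}$, without loops or multiple edges. The degree $d\geq 3$ may be fixed or depend on $n$. Let $M$ be the adjacency matrix of $\cG$, and $\lambda$ its second largest singular value. For $S\subset[n]$ put
\begin{align*}
d_S(i)=\sum_{j\in S}M_{ij},\qquad N(S)=\{i:d_S(i)\geq1\}.
\end{align*}
We call $i$ a \emph{unique neighbor} of $S$ if $d_S(i)=1$. Throughout, $c>0$ is a sufficiently small absolute constant.

\begin{assumption}\label{a:exp}
We have $\lambda\leq cd$. Moreover, for both $M$ and $M^{\mathsf T}$, every set $S$ with $|N(S)|\leq3\ln n$ has at least $5|S|$ unique neighbors.
\end{assumption}

The second condition is vacuous if $d>3\ln n$, and it always holds if the girth is at least $6\ln\ln n$; see Remark \ref{r:girth}. Since $nd=\tr M^{\mathsf T}M\leq d^2+n\lambda^2$, the first condition forces $d\geq\min\{n/2,1/(2c^2)\}$. So we may assume that $d$ exceeds any given absolute constant.

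Give each edge an independent uniform sign $\xi_{ij}$, with $\xi_{ij}=\xi_{ji}$ in the undirected case. Let $D=D_n$ be any deterministic diagonal integer matrix, and define
\begin{align*}
A=D+(\xi_{ij}M_{ij})_{i,j\in[n]},\qquad \cok_pA=\bZ_p^n/A\bZ_p^n.
\end{align*}
For a finite abelian $p$-group $V$, set
\begin{align*}
\mu(V)&=\frac{1}{|\Aut V|}\prod_{i\geq1}(1-p^{-i})&&\text{(directed case)},\\
\mu(V)&=\frac{\#\{\text{perfect symmetric pairings }V\times V\to\bC^*\}}{|V|\,|\Aut V|}\prod_{i\geq1}(1-p^{1-2i})&&\text{(undirected case)}.
\end{align*}
As the size goes to infinity, the probability that a Haar distributed square matrix over $\bZ_p$ has cokernel $V$ tends to the first expression \cite{FW}. For a Haar distributed symmetric matrix it tends to the second \cite{CKLPW}. These are the only results on random matrices that we use.

\begin{theorem}\label{t:cok}
Suppose that Assumption \ref{a:exp} holds. For every odd prime $p$ and every finite abelian $p$-group $V$,
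\begin{align*}
\lim_{n\to\infty}\bP(\cok_pA\cong V)=\mu(V).
\end{align*}
\end{theorem}

Taking $V=0$, we see that $p$ divides $\det A$ with limiting probability $1-\mu(0)\leq1/(p-1)$. Now fix $z\in\bC$. It can be an eigenvalue of $A$ only if it is an algebraic integer, say with minimal polynomial $f$. There are arbitrarily large primes $p$ dividing $f(t)$ for some integer $t$. If $z$ is an eigenvalue, then $f$ divides the characteristic polynomial, so $p$ divides $\det(A-t)$. Applying Theorem \ref{t:cok} with $D-t$ in place of $D$, and letting $p$ grow, we get the following.

\begin{theorem}\label{t:real}
Suppose that Assumption \ref{a:exp} holds. For every fixed $z\in\bC$,
\begin{align*}
\lim_{n\to\infty}\bP(\det(A-z)=0)=0.
\end{align*}
In particular $A$ is invertible over $\bR$ with high probability.
\end{theorem}

In the undirected case the signs define a uniformly random $2$-lift $\widetilde\cG$ of $\cG$. Over $\bZ_p$, with $p$ odd, its Laplacian splits as the direct sum of the Laplacian of $\cG$ and $dI-(\xi_{ij}M_{ij})$. Writing $\Jac_p$ for the $p$-Sylow subgroup of the sandpile group, we obtain a Cohen--Lenstra law for double covers.

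\begin{theorem}\label{t:lift}
Let $\cG$ be undirected and satisfy Assumption \ref{a:exp}, and let $p$ be an odd prime. With high probability $\widetilde\cG$ is connected and $\Jac_p(\widetilde\cG)\cong\Jac_p(\cG)\oplus V_n$, where the law of $V_n$ converges to $\mu$.
\end{theorem}

\begin{remark}\label{r:girth}
Suppose that $|N(S)|\leq3\ln n$, so that $|S|\leq 3\ln n$, and that $S$ has fewer than $5|S|$ unique neighbors. In the bipartite graph with biadjacency matrix $M$, pair up the edges from $S$ at each non-unique neighbor. This gives a multigraph on $S$ with at least $(d-5)|S|/3\geq2|S|$ edges. It has a subgraph of minimum degree at least three, hence a cycle of length at most $2\log_2|S|+2$. For large $n$, the bipartite graph therefore has a cycle shorter than $6\ln\ln n$, and in the undirected case so does $\cG$. (By the girth of a directed graph we mean that of this bipartite graph.) In particular, the theorems apply to the Ramanujan graphs of Lubotzky, Phillips and Sarnak \cite{LPS} of large fixed degree. The bipartite ones fall under the directed case.
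\end{remark}

\begin{remark}
A local condition is needed below logarithmic degree. Replacing each entry of $M$ by a constant $2\times2$ block preserves $\lambda/d$ and makes the rows equal in pairs. If the resulting directed graph has $2^d=o(n)$, then with high probability the signs agree on some pair, and the signed matrix is singular. On the other hand, our constant $c$ is very small, so we do not reach small degrees such as $d=3$. We also make no claim on the rate of convergence.
\end{remark}

\section{Dense Matrix Interpretation}\label{s:dense}
In this section we express the cokernel of $A$, after a few signs are reversed, as the cokernel of a matrix of bounded size. Fix an odd prime $p$ and $R=\bZ/p^\nu\bZ$, with $\nu\geq 1$. \emph{Kernels and ranks are taken over $\bF_p$, after reduction modulo $p$}, unless stated otherwise. We write $\cok_R$ for the cokernel over $R$.

We treat the two cases together. In the undirected case let $\Gamma=\cG$ and $\hA=A$. In the directed case let $\Gamma$ be the bipartite graph with biadjacency matrix $M$, and
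\begin{align*}
\hA=\begin{pmatrix}0&A\\A^{\mathsf T}&0\end{pmatrix},\qquad \cok_R\hA\cong\cok_RA\oplus\cok_RA.
\end{align*}
The rows and the columns of $A$ then form two opposite \emph{sides} of $\Gamma$. In the undirected case we say that $\Gamma$ has one side, which is opposite to itself. A matrix indexed by vertices of $\Gamma$ is \emph{admissible} if its nonzero entries join opposite sides. Thus $\hA$ is symmetric and admissible. Inverses and triple products of admissible matrices are admissible.

A \emph{random cherry} $y=(y^0,y^1,y^2)$ consists of a uniform vertex $y^0$, taken among the rows in the directed case, and a uniform ordered pair of distinct neighbors of $y^0$ in $\Gamma$. A \emph{random edge} has the law of $(y^0,y^1)$. Any fixed number of independent random edges and cherries are disjoint with high probability.

We will use the following fact twice. Let $\Theta$ be symmetric and supported on $T\times T$, with $\Theta_{TT}$ invertible. If restriction to $T$ maps $\ker\hA$ onto $\bF_p^T$, then
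\begin{align}\label{e:drop}
\ker(\hA+\Theta)=\{v\in\ker\hA:v_T=0\}.
\end{align}
Indeed, if $(\hA+\Theta)v=0$, then $w^{\mathsf T}\Theta v=0$ for all $w\in\ker\hA$, so $v_T=0$.

To define a Green's function we first remove the kernel. Let $e_1,e_2,\dots$ be independent random edges, independent of the signs. Let $\kappa=\dim\ker\hA$, and let $\tau$ be the least $s\geq 0$ such that no nonzero vector of $\ker\hA$ vanishes at all endpoints of $e_1,\dots,e_s$. Among the endpoints of $e_1,\dots,e_\tau$, choose a set $\Lambda$ such that restriction $\ker\hA\to\bF_p^\Lambda$ is bijective. Then $|\Lambda|=\kappa\leq2\tau$. In the directed case $\Lambda$ has $\kappa/2$ vertices on each side. So we can choose a symmetric admissible permutation matrix $P$ on $\Lambda\times\Lambda$, which we extend by zero. Both choices are made by a fixed rule. By \eqref{e:drop}, the matrix
\begin{align*}
G=(\hA+P)^{-1}
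\end{align*}
exists over $R$. We write $G(x,y)$ for its submatrix with rows $x$ and columns $y$.

\begin{proposition}\label{p:dense}
The rows of $G$ indexed by $\Lambda$ reduce to a basis of $\ker\hA$, and $B=G(\Lambda,\Lambda)-P_{\Lambda\Lambda}^{-1}$ vanishes modulo $p$. Let $\hA+\Delta$ be obtained by reversing the signs of some disjoint edges, whose vertex set $Y$ is disjoint from $\Lambda$. Then
\begin{align}\label{e:dense}
\cok_R(\hA+\Delta)\cong\cok_R\begin{pmatrix}B&G(\Lambda,Y)\\G(Y,\Lambda)&G(Y,Y)+\Delta_{YY}^{-1}\end{pmatrix}.
\end{align}
\end{proposition}

\begin{proof}
Every $v\in\ker\hA$ satisfies $v\equiv GPv$ modulo $p$, and $v_\Lambda$ is arbitrary. This gives the first two claims. Put $T=\Lambda\cup Y$ and $\Theta=\Delta-P$. The block $\Theta_{TT}$ is invertible, because $p$ is odd. The matrix $G(\hA+\Delta)=I+G\Theta$ agrees with the identity in the columns outside $T$. Its cokernel is therefore that of $I+G(T,T)\Theta_{TT}$, which equals that of $\Theta_{TT}^{-1}+G(T,T)$.
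\end{proof}

\section{Proof of Theorem \ref{t:cok}}
If the reversed edges are chosen independently of the signs, then $\hA+\Delta$ has the law of $\hA$. It therefore suffices to understand the righthand side of \eqref{e:dense}. In Section \ref{s:ld} we show that vectors annihilated by all but a few rows of $A$ have large support. In Section \ref{s:corank} we deduce that $\tau$ is bounded in probability. Section \ref{s:equi} proves the equidistribution of $G$, and Section \ref{s:compare} compares \eqref{e:dense} with a uniform matrix.

\subsection{Large deviation estimate}\label{s:ld}
For $|S|=\sigma n>0$, the bound $\lambda\leq cd$ gives $\sum_i(d_S(i)-\sigma d)^2\leq c^2d^2|S|$. By the Cauchy--Schwarz and Markov inequalities,
\begin{align}\label{e:mix}
|N(S)|\geq\frac{|S|}{\sigma+c^2},\qquad
\Big|\Big\{i:d_S(i)<\frac{\sigma d}2\Big\}\Big|\leq\frac{4c^2n}{\sigma},\qquad
\sum_{i\in S}d_S(i)\leq(\sigma+c)d|S|.
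\end{align}
Call $\Sigma\subset[n]$ \emph{scattered} if $d>3\ln n$, or if $|N(\{j\})\cap\Sigma|\leq3$ for all $j$. The support of a subspace is the union of the supports of its vectors. Put $\gamma=10^{-3}$.

\begin{proposition}\label{p:ld}
Fix $K$. Let $\Sigma$ be a deterministic scattered set with $|\Sigma|\leq K$, and let $\mathcal V=\{v\in\bF_p^n:(Av)_i=0\text{ for all }i\notin\Sigma\}$. With probability $1-o(1)$, uniformly in $\Sigma$,
\begin{enumerate}[label=(\roman*)]
\item every nonzero $v\in\mathcal V$ has support larger than $\gamma n$;
\item every subspace $W\subset\mathcal V$ with $\dim W\geq300$ has support larger than $0.9n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Call two columns \emph{linked} if some row of $M+I$ is nonzero in both. The restriction of $v\in\mathcal V$ to a connected component of its support, in this sense, lies in $\mathcal V$. So it suffices to exclude connected supports $S$ with $1\leq |S|\leq\gamma n$. Put $g=|N(S)|$. By \eqref{e:mix}, $|S|\leq g/900$.

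Suppose first that $g\leq3\ln n$, so that $d\leq3\ln n$. At least $4|S|$ unique neighbors $i$ lie outside $S$. Each has $(Av)_i\neq0$ and so belongs to $\Sigma$. Then some $j\in S$ has four neighbors in $\Sigma$, a contradiction.

Now fix $S$ with $g>3\ln n$. The set $Z=N(S)\setminus(S\cup\Sigma)$ has size at least $0.99g$. The signs in $Z\times S$ are independent in both cases. Reveal the rows of $Z$ one at a time, and consider the space of vectors supported in $S$ which the revealed rows annihilate. While this space contains a vector with support $S$, the next row lowers its dimension with conditional probability at least $1/2$. By Hoeffding's inequality, the probability that $S$ is the support of a vector of $\mathcal V$ is at most
\begin{align}\label{e:oneS}
\bP\big(\mathrm{Bin}(|Z|,1/2)\leq|S|\big)\leq e^{-0.45g}.
\end{align}

To count the sets $S$, build $T\subset S$ by repeatedly adding a column $j\in S$ with at least $d/2$ neighbors outside $N(T)$. At the end $|T|\leq2g/d$, and each $j\in S$ has more than $d/2$ neighbors in $N(T)$. At most $2|N(T)|\leq2g$ columns of $M$ have this last property. Moreover, each element of $S\setminus T$ is linked to $T$. So $T$ is connected in the third power of the linking graph, which has degree at most $(d+1)^6$. A graph with $n$ vertices and maximum degree $L$ has at most $n(eL)^t$ connected sets of size $t$. Since $d$ is large, the number of sets $S$ with a given $g$ is at most
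\begin{align*}
\sum_{t\leq2g/d}n\big(e(d+1)^6\big)^t\sum_{j\leq g/900}\binom{2g}{j}\leq2ne^{0.05g}.
\end{align*}
Multiplying by \eqref{e:oneS} and summing over $g>3\ln n$ gives $O(n^{-0.2})$.

(ii) Put $\rho=2^{-200}$. Call a subspace \emph{thick} if at most a fraction $\rho^2/2$ of its vectors have support of size at most $\gamma n$. When (i) holds, every $W$ as in (ii) is thick, since $3^{-300}\leq\rho^2/2$. By Fourier inversion, row $i$ of $A$ annihilates a fixed subspace $W$ with probability at most
\begin{align*}
q_i(W)=\bE_{w\in W}\prod_{j:M_{ij}=1}|\cos(2\pi w_j/p)|.
\end{align*}
If $\ell\geq 1$ of the $w_j$ in this product are nonzero, H\"older's inequality bounds its average over the nonzero multiples of $w$ by
\begin{align*}
\frac1{p-1}\sum_{t=1}^{p-1}|\cos(\pi t/p)|^\ell\leq\frac2{p-1}\sum_{t\geq1}e^{-\ell\pi^2t^2/(2p^2)}\leq\frac2{\sqrt\ell}.
\end{align*}
For thick $W$, \eqref{e:mix} therefore gives, if $c$ is small,
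\begin{align*}
\frac1n\sum_iq_i(W)\leq\frac{\rho^2}2+\frac{4c^2}\gamma+\frac2{\sqrt{\gamma d/2}}\leq\rho^2.
\end{align*}
So $q_i(W)\leq\rho$ for all but $\rho n$ rows.

Let $S,Z\subset[n]$, disjoint in the undirected case. Let $U$ be a space of vectors supported in $S$, independent of the signs in $Z\times S$. We claim that
\begin{align}\label{e:thick}
\bP\left(\begin{gathered}\dim U\leq|Z|-0.02n,\text{ and the rows in $Z$}\\ \text{annihilate a thick subspace of $U$}\end{gathered}\right)\leq2^n\rho^{0.019n}=2^{-2.8n}.
\end{align}
Reveal the rows of $Z$ adaptively, and let $U'\subset U$ be the subspace annihilated by the rows revealed so far. If $U'$ contains a thick subspace $W'$ and more than $\rho n$ rows remain, reveal one with $q_i(W')\leq\rho$. Then $\dim U'$ fails to drop with conditional probability at most $\rho$. On the event in \eqref{e:thick} the process lasts at least $|Z|-\rho n$ steps, so there are at least $0.019n$ failures. A union bound over their times proves \eqref{e:thick}.

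Suppose that (i) holds and that $W$ violates (ii), with support $S$. In the directed case, the event in \eqref{e:thick} occurs for $U=\bF_p^S$ and $Z=[n]\setminus\Sigma$. In the undirected case put $n_0=\lfloor0.01n\rfloor$. If $\dim\ker A_{SS}\leq5n_0$, the event occurs for
\begin{align*}
U=\ker A_{S\setminus\Sigma,S},\qquad Z=[n]\setminus(S\cup\Sigma),
\end{align*}
because $\dim U\leq5n_0+K$ and $|Z|\geq0.1n-K$.

It remains to treat $\dim\ker A_{SS}>5n_0$. If an index $i$ in the support of the kernel is deleted from a symmetric matrix, the new kernel consists exactly of the old null vectors vanishing at $i$. To see this, pair a new null vector with an old one which is nonzero at $i$, as in \eqref{e:drop}. Repeated deletion gives a partition $S=S'\cup Z$, with $|Z|>4n_0$, such that $U=\ker A_{S'S'}$ has dimension $n_0$ and is annihilated by the rows in $Z$. A uniform vector of $U$ has $n_0$ independent uniform coordinates, so $U$ is thick for large $n$. The event in \eqref{e:thick} thus occurs for $(S',Z)$.

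In all we have used at most $2^n+3^n$ events of the form \eqref{e:thick}, and (ii) follows.
\end{proof}

\subsection{Corank estimate}\label{s:corank}
We first restate Proposition \ref{p:ld} in terms of edges of $\Gamma$. From now on $r=301$.

\begin{proposition}\label{p:edge}
Let $\Sigma$ be the vertex set of a fixed number of independent random edges and cherries, independent of the signs. With high probability, the following holds for the vectors $v$ over $\bF_p$ such that $\hA v$ is supported in $\Sigma$.
\begin{enumerate}[label=(\roman*)]
\item Each such $v\neq0$ has nonzero restriction to at least a fraction $\gamma$ of the edges.
\item Let $W$ be a space of such vectors, supported on one side, with $\dim W\geq r$. In the directed case, the restriction of $W$ to an edge has dimension one for at least $90\%$ of the edges. In the undirected case it has dimension two for at least $65\%$ of the edges.
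\end{enumerate}
\end{proposition}

\begin{proof}
If $d\leq3\ln n$, then with high probability no vertex has neighbors in two of the sampled edges or cherries. So Proposition \ref{p:ld} applies to $A$ and to $A^{\mathsf T}$. This gives (i) and the directed case of (ii).

In the undirected case, each vertex defines a linear functional on $W$ by evaluation. At most $0.1n$ of these vanish. Group the other vertices into classes with proportional functionals. A subspace of dimension at least $300$ vanishes on any given class, so each class has at most $0.1n$ vertices. By \eqref{e:mix}, at most a fraction $0.1+c$ of the edges lie inside a class. The restriction therefore has dimension two for a fraction at least $0.7-c$ of the edges.
\end{proof}

\begin{proposition}\label{p:tight}
We have $\lim_{s\to\infty}\limsup_{n\to\infty}\bP(\tau>s)=0$.
\end{proposition}

\begin{proof}
Reverse the sign of one random edge, and let $\kappa'$ be the new corank of $\hA$. It has the same law as $\kappa$, and $|\kappa'-\kappa|\leq2$. Suppose that $\kappa\geq2r$ and that Proposition \ref{p:edge} holds with $\Sigma=\emptyset$. Then $\ker\hA$ restricts onto $\bF_p^2$ on at least $65\%$ of the edges; in the directed case we apply (ii) to each side. On these edges $\kappa'=\kappa-2$, by \eqref{e:drop}. So the conditional mean of $\kappa'-\kappa$ is at most $-0.6$. Uniformly in integers $t\geq2r$, it follows that
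\begin{align*}
0=\bE[(\kappa'-t)_+-(\kappa-t)_+]\leq-0.6\,\bP(\kappa\geq t+2)+2\,\bP(|\kappa-t|\leq1)+o(1).
\end{align*}
Averaging over $2r\leq t<2r+L$ gives $\bP(\kappa>2r+L)\leq10/L+o(1)$. By Proposition \ref{p:edge}(i) and a union bound over the kernel,
\begin{align*}
\bP(\tau>s)\leq10/L+p^{2r+L}(1-\gamma)^s+o(1).
\end{align*}
Let $n$, $s$ and $L$ go to infinity, in this order.
\end{proof}

\subsection{Equidistribution estimate}\label{s:equi}
For a function $F$ of two cherries, define the box norm by
\begin{align*}
\|F\|_\square^4=\bE_{y,y',z,z'}F(y,z)\overline{F(y,z')}\,\overline{F(y',z)}F(y',z'),
\end{align*}
where the four cherries are independent and random. Two applications of the Cauchy--Schwarz inequality give
\begin{align}\label{e:box}
|\bE_{y,z}f(y)g(z)F(y,z)|\leq\|F\|_\square\qquad\text{if }|f|,|g|\leq1.
\end{align}
Let $\chi$ be a nontrivial additive character of $R$, and let $C\in R^{3\times3}$ be admissible. With $\langle\cdot,\cdot\rangle$ the entrywise pairing, put
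\begin{align*}
F_C(y,z)=\chi(\langle C,G(y,z)\rangle).
\end{align*}

\begin{proposition}\label{p:equi}
Suppose that $C$ is supported on its first two rows and columns, and that $C\not\equiv0$ modulo $p$. Then $\bE\|F_C\|_\square^4\to0$.
\end{proposition}

We begin with an estimate for bilinear forms. Given $\delta>0$, call a value of a random variable \emph{heavy} if it has probability at least $\delta$. For $a=(a_1,\dots,a_k)$ with random blocks $a_i\in R^6$, let $\mathcal D(a)$ be the set of vectors which vanish outside one block $i$, and there equal a difference of two heavy values of $a_i$.

\begin{proposition}\label{p:bilinear}
Let $a_1,\dots,a_k,b_1,\dots,b_k\in R^6$ be independent, let $\Phi$ be a bilinear form over $R$, and let $L,L'$ be linear forms. Suppose that the matrix $(\Phi(f,g))_{f\in\mathcal D(a),g\in\mathcal D(b)}$ has rank at least $t$. Then
\begin{align*}
|\bE\chi(\Phi(a,b)+L(a)+L'(b))|\leq\varepsilon(t),
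\end{align*}
where the function $\varepsilon$ depends only on $\delta$ and $R$, and $\varepsilon(t)\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
The rows or columns from one block have rank at most six. Select independent rows from distinct blocks, and then independent columns of these rows from distinct blocks. This yields an invertible submatrix of order $t'\geq t/36$ which uses each block at most once on each side.

With probability $2\delta$, each selected variable can be generated by a fair coin choosing between its two selected heavy values. Keep the rows generated by coins, fix a basis of columns for them, and keep the columns in this basis generated by coins. This leaves an invertible submatrix $Q$ whose order $j$ has law $\mathrm{Bin}(t',4\delta^2)$. Condition on everything except the corresponding $2j$ coins. Up to a phase, the expectation becomes
\begin{align*}
\bE\chi\big(\zeta^{\mathsf T}(Q\eta+l)+l'^{\mathsf T}\eta\big),
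\end{align*}
for fixed $l,l'\in R^j$ and independent uniform $\zeta,\eta\in\{0,1\}^j$. Given $\eta$, the average over $\zeta$ has modulus at most $\cos(\pi/|R|)^J$, where $J$ is the number of coordinates of $Q\eta+l$ which are nonzero modulo $p$. The map $\eta\mapsto Q\eta+l$ is injective modulo $p$, so $\bP(J<J_0)\leq(pj)^{J_0}2^{-j}$ for $j\geq1$. Let $t$ and then $J_0$ go to infinity.
\end{proof}

For an edge or cherry $x$ and a pair of cherries $u=(y,y')$, put
\begin{align*}
a(x,u)=G(x,y)-G(x,y').
\end{align*}
Let $\beta\in\bF_p^{3\times\ell}$, with $\ell\in\{1,2\}$, have independent columns, each supported on one side of a cherry. Let $\cB_\beta$ be the space of $2\times\ell$ matrices over $\bF_p$ in which each column is supported on the side of an edge opposite to the corresponding column of $\beta$. If $x$ is an edge, then $a(x,u)\beta\in\cB_\beta$. The dimension of $\cB_\beta$ is $m=2\ell$ in the undirected case and $m=\ell$ in the directed case.

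For independent pairs $u_0,\dots,u_r$ of independent random cherries, define
\begin{align}\label{e:spread}
\mathfrak d_\beta(u_0,\dots,u_r)=\bE_x\dim\spn\{(a(x,u_j)-a(x,u_0))\beta:1\leq j\leq r\},
\end{align}
where $x$ is a random edge. We say that $\beta$ is \emph{spread} if $\mathfrak d_\beta\geq0.6m$ with high probability. This depends only on the column space of $\beta$. The next proposition is the main step: it improves randomness in more than half of the dimensions to equidistribution.

\begin{proposition}\label{p:boost}
Suppose that $C\equiv\beta\beta'^{\mathsf T}$ modulo $p$, where $\beta,\beta'\in\bF_p^{3\times\ell}$ are spread and their corresponding columns lie on opposite sides. Then $\bE\|F_C\|_\square^4\to0$.
\end{proposition}

\begin{proof}
Fix integers $s$ and $k$. We will let $n$, $k$ and $s$ go to infinity, in this order. Take random edges $x_1,x_2,\dots$ and pairs of random cherries $u=(y,y')$ and $w=(z,z')$. These are independent of each other, of the signs and of the $e_i$. Put $a_i=a(x_i,u)$, $b_i=a(x_i,w)$, and
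\begin{align*}
h=\langle C,G(y,z)-G(y,z')-G(y',z)+G(y',z')\rangle.
\end{align*}
Then $\bE\|F_C\|_\square^4=\bE\chi(h)$.

\emph{Step 1: conditional independence.} Let $\cF_t$ be generated by the signs, all the edges $e_i$ and $x_i$, and the values
\begin{align}\label{e:pins}
(a(e_i,u),a(e_i,w))_{i\leq s},\qquad(a_i,b_i)_{i\leq t}.
\end{align}
Let $H$ denote Shannon entropy, averaged over the conditioning, and put
\begin{align*}
\alpha_t=H(a_{t+1},b_{t+1}\mid\cF_t),\qquad\alpha'_t=H(a_{t+1},b_{t+1}\mid\cF_t,h).
\end{align*}
The $x_i$ are exchangeable, so both sequences are nonincreasing. They are bounded by $12\ln|R|$. By the chain rule, the nonnegative numbers $\alpha_t-\alpha_t'$ sum to at most $H(h)\leq\ln|R|$. Given $\cF_t$, consider the joint law of $h$ and the $k$ pairs $(a_i,b_i)$, $t<i\leq t+k$. Its expected relative entropy with respect to the product of its $k+1$ marginals is
\begin{align*}
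k\alpha_t-\sum_{j=0}^{k-1}\alpha'_{t+j}\leq k(\alpha_t-\alpha_{t+k})+k(\alpha_{t+k}-\alpha'_{t+k}).
\end{align*}
By averaging, this is at most $13\ln|R|/k$ for some deterministic $t<k^3$, which we now fix.

The values in \eqref{e:pins} concern $u$ and $w$ separately. So given $\cF_t$, the pairs $u$ and $w$ are independent, and each is uniform on a cell of a partition with at most $n_*=|R|^{6(s+k^3)}$ cells. In particular $a_i$ and $b_i$ are conditionally independent. By Pinsker's inequality, the conditional law of
\begin{align}\label{e:indep}
h,\ a_{t+1},\dots,a_{t+k},\ b_{t+1},\dots,b_{t+k}
\end{align}
is within expected total variation distance $O_R(k^{-1/2})$ of the product of its $2k+1$ marginals.

\emph{Step 2: the marginals are nondegenerate.} The partition depends only on the signs, the $e_i$ and $x_1,\dots,x_t$. Sample $u_0,\dots,u_r$ independently from the cell of $u$. Cells of measure less than $\eta$ have total measure at most $n_*\eta$. On the other cells, the law of $(u_0,\dots,u_r)$ has density at most $\eta^{-r}$ with respect to independent sampling. Since $\eta>0$ is arbitrary, we still have $\mathfrak d_\beta\geq0.6m$ with high probability. Hence, with high probability, the mean of $\mathfrak d_\beta$ over samples from the cell of $u$ is at least $0.59m$.

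Take $\delta=(100(r+1)|R|^6)^{-1}$. For an edge $x$, consider the law of $a(x,\cdot)$ on the cell of $u$. Let $\cN(x)\subset\cB_\beta$ be spanned by the differences of its heavy values, multiplied by $\beta$. All of $a(x,u_0),\dots,a(x,u_r)$ are heavy with probability at least $0.99$, and then the span in \eqref{e:spread} lies in $\cN(x)$. So $\bE_x\dim\cN(x)\geq0.58m$ with high probability. Define $\cN'(x)$ in the same way from $w$ and $\beta'$. The edges $x_{t+1},\dots,x_{t+k}$ are independent of $G$ and of the two cells. By Chebyshev's inequality, with probability $1-O(1/k)-o(1)$,
\begin{align}\label{e:dims}
\sum_{i=t+1}^{t+k}\dim\cN(x_i)\geq0.55km,\qquad\sum_{i=t+1}^{t+k}\dim\cN'(x_i)\geq0.55km.
\end{align}

\emph{Step 3: reversing signs.} Reverse the signs of $x_{t+1},\dots,x_{t+k}$. Define $\hA',\tau',P',G',h'$ from the new signs, with the same $e_i$, $u$ and $w$. Then $h'$ has the law of $h$. Let $X$ be the vertex set of the reversed edges, and let $T$ consist of $X$ and the endpoints of $e_1,\dots,e_s$. Outside an event in $\cF_t$ of probability at most $2\bP(\tau>s)+o(1)$, these $k+s$ edges are disjoint and $\tau,\tau'\leq s$. Then $\Theta=(\hA'+P')-(\hA+P)$ is supported on $T\times T$ and has rank at least $2k$. The resolvent identity gives
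\begin{align*}
G'=G-G\Psi G,\qquad\Psi=\Theta-\Theta G'\Theta=\Theta G'(\hA+P).
\end{align*}
The matrix $\Psi$ is symmetric, admissible, supported on $T\times T$ and $\cF_t$-measurable. It has the same rank as $\Theta$. As $|T\setminus X|=2s$, the block $\Psi_{XX}$ has corank at most $4s$.

Stack the $a_i$ and $b_i$ in \eqref{e:indep} into matrices $a,b\in R^{2k\times3}$. The values $a(e_i,u)$ and $a(e_i,w)$, $i\leq s$, are $\cF_t$-measurable, so
\begin{align}\label{e:hprime}
h'=h-\Phi(a,b)-L(a)-L'(b)-h_0,\qquad\Phi(a,b)=\langle C,a^{\mathsf T}\Psi_{XX}b\rangle,
\end{align}
where $h_0\in R$ and the linear forms $L,L'$ are $\cF_t$-measurable. Modulo $p$,
\begin{align*}
\Phi(a,b)\equiv\tr\big((a\beta)^{\mathsf T}\Psi_{XX}(b\beta')\big).
\end{align*}
View the righthand side as a form on $\cB_\beta^k\times\cB_{\beta'}^k$. Corresponding columns of $\beta$ and $\beta'$ lie on opposite sides and $\Psi$ is admissible. So an element of the left radical has all its columns in $\ker\Psi_{XX}$, and the form has rank at least $km-8s$. By \eqref{e:dims}, its restriction to $\bigoplus_i\cN(x_i)\times\bigoplus_i\cN'(x_i)$ has rank at least
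\begin{align*}
km-8s-2(0.45km)\geq0.1k-8s.
\end{align*}
This is the rank which appears in Proposition \ref{p:bilinear}. Replace the conditional law of \eqref{e:indep} by the product of its marginals, and apply that proposition to \eqref{e:hprime}. We get
\begin{align*}
|\bE\chi(h)|=|\bE\chi(h')|\leq\varepsilon(0.1k-8s)+O_R(k^{-1/2})+2\bP(\tau>s)+o(1).
\end{align*}
The claim follows from Proposition \ref{p:tight}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:equi}]
We apply Proposition \ref{p:boost} twice.

First let $\ell=1$. For $u=(y,y')$, let $f_u$ be the vector equal to $\beta$ on $y$, to $-\beta$ on $y'$, and to zero elsewhere. With high probability the cherries in $u_0,\dots,u_r$ are disjoint. Then the vectors $v_j=G(f_{u_j}-f_{u_0})$, $1\leq j\leq r$, are independent over $\bF_p$ and supported on one side. Their restrictions to $x$ are the vectors in \eqref{e:spread}. Moreover $\hA v_j=f_{u_j}-f_{u_0}-Pv_j$. If $\tau\leq s$, this is supported on the cherries and on $e_1,\dots,e_s$. Propositions \ref{p:edge} and \ref{p:tight} give $\mathfrak d_\beta\geq0.65m$ with high probability. So every $\beta$ with $\ell=1$ is spread, and
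\begin{align}\label{e:rankone}
\bE\|F_C\|_\square^4\to0\qquad\text{for every admissible $C\in R^{3\times3}$ of rank one.}
\end{align}

It remains to treat $C$ of rank two. For this it suffices to show that the matrix $\beta$ formed by the first two columns of the identity is spread. Now $m=4$ in the undirected case and $m=2$ in the directed case. For a cherry $x$, put
\begin{align*}
Z_j(x)=(a(x,u_j)-a(x,u_0))\beta\in\bF_p^{3\times2},\qquad\mathcal Z(x)=\spn\{Z_j(x):1\leq j\leq r\}.
\end{align*}
Admissibility allows $m/2$ nonzero entries in the first row of $Z_j(x)$, and $m/2+1$ in its first column. Let $\pi$ be the projection onto either of these two sets of entries.

Consider the law of $(\pi Z_j(x))_{j\leq r}$ for a random cherry $x$, with everything else fixed, and write $u_j=(y_j,y_j')$. Each nontrivial Fourier coefficient has the form $\bE_xF_{C'}(x,y_j)\varphi(x)$ for some $j\geq1$. Here $C'$ is admissible of rank one, the character has order $p$, and $\varphi$ has modulus one and does not depend on $y_j$. By \eqref{e:box} and \eqref{e:rankone}, this coefficient tends to zero in probability. So the law is asymptotically uniform. In dimension at most three, $r$ uniform vectors fail to span with probability at most $p^{3-r}$. Therefore, with high probability, for $99\%$ of the cherries $x$ the projection of $\mathcal Z(x)$ onto the row $x^0$ has dimension $m/2$, while $\dim\mathcal Z(x)\geq m/2+1$.

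For such a cherry, the projections of $\mathcal Z(x)$ onto the rows $(x^0,x^1)$ and onto the rows $(x^0,x^2)$ both have dimension at least $m/2$. They cannot both have dimension $m/2$, since the row $x^0$ would then determine the other two rows on $\mathcal Z(x)$. Both $(x^0,x^1)$ and $(x^0,x^2)$ are random edges. Hence $\mathfrak d_\beta\geq0.99(m+1)/2\geq0.6m$ with high probability, and $\beta$ is spread.
\end{proof}

\subsection{Comparison with a uniform matrix}\label{s:compare}
Proposition \ref{p:equi} says nothing about the diagonal blocks $G(y,y)$. We show that they do not affect the cokernel. Let $Y$ be the vertex set of $K$ disjoint edges, with $K$ even. Let $\mathcal S$ be the group of symmetric admissible matrices in $R^{Y\times Y}$, divided into $2\times2$ blocks according to the edges.

\begin{proposition}\label{p:compare}
Let $B\in R^{\Lambda\times\Lambda}$ be symmetric, admissible and zero modulo $p$. Let $E\in R^{\Lambda\times Y}$ be admissible of rank $\kappa=|\Lambda|\leq K/4$. Let $X$ be uniform in $\mathcal S$, conditioned on arbitrary values of its diagonal blocks. Then the law of
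\begin{align}\label{e:border}
\cok_R\begin{pmatrix}B&E\\E^{\mathsf T}&X\end{pmatrix}
\end{align}
is within total variation distance $\varepsilon_K$ of that of the cokernel of a uniform symmetric admissible matrix of order $2K-\kappa$, with sides of equal size. Here $\varepsilon_K$ depends only on $K$ and $R$, and tends to zero as $K\to\infty$.
\end{proposition}

\begin{proof}
First let $X$ be uniform, without conditioning. After a change of basis of $R^Y$ preserving the sides, we may assume that $E=(E_1,0)$ with $E_1$ invertible. The block $\left(\begin{smallmatrix}B&E_1\\E_1^{\mathsf T}&X_{11}\end{smallmatrix}\right)$ is invertible, since $B\equiv0$. Its Schur complement is $X_{22}$ minus a symmetric admissible matrix independent of $X_{22}$. It is therefore uniform, and the two laws agree exactly.

Now let $f(X)$ be the indicator that \eqref{e:border} belongs to a given set of isomorphism classes. As $p$ is odd, the characters of $\mathcal S$ are $X\mapsto\exp(2\pi\mathrm i\tr(QX)/|R|)$, with $Q\in\mathcal S$. Conditioning on the diagonal blocks changes the mean of $f$ by at most $\sum|\widehat f(Q)|$, summed over block diagonal $Q\neq0$. If $g$ is invertible, preserves the sides and satisfies $Eg=E$, then $f(g^{\mathsf T}Xg)=f(X)$, so $\widehat f(gQg^{\mathsf T})=\widehat f(Q)$. By Parseval's identity, $|\widehat f(Q)|^2$ is at most the reciprocal of the size of the orbit of $Q$.

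Suppose that $Q$ has $j\geq1$ nonzero blocks. Select $\min\{j,K/2\}\geq j/2$ of them, and in each choose a vertex $i$ whose row in $Q$ is nonzero. Consider the vectors $w_i\in R^Y$ with $Ew_i=0$ over $R$, supported on the side of $i$ and outside the selected blocks. By the Smith normal form, they have at least $p^{K/2-\kappa}\geq p^{K/4}$ distinct reductions modulo $p$. Let $g$ be obtained from the identity by adding $w_i$ to column $i$, for each chosen $i$. It is unipotent, preserves the sides and satisfies $Eg=E$. If $a$ is outside the selected blocks and $b$ is in the block of $i$, then
\begin{align*}
(gQg^{\mathsf T})_{ab}=w_i(a)Q_{ib}.
\end{align*}
These entries determine $w_i$ modulo $p$. So the orbit has at least $p^{jK/8}$ elements. There are at most $(K|R|^3)^j$ such matrices $Q$, and we may take $\varepsilon_K=\sum_{j=1}^K(K|R|^3p^{-K/16})^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cok}]
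Choose $\nu$ with $p^{\nu-1}V=0$. Put $\widehat V=V$ in the undirected case and $\widehat V=V\oplus V$ in the directed case. Then $\cok_pA\cong V$ if and only if $\cok_R\hA\cong\widehat V$.

Fix $s$ and an even $K\geq8s$. Reverse the signs of $K$ new independent random edges $y_1,\dots,y_K$, with vertex set $Y$. This preserves the law of $\hA$. By Propositions \ref{p:dense} and \ref{p:edge}(i), outside an event of probability at most
\begin{align}\label{e:error}
\bP(\tau>s)+p^{2s}(1-\gamma)^K+o(1),
\end{align}
we have $\kappa\leq2s$, the identity \eqref{e:dense} applies, and $G(\Lambda,Y)$ has rank $\kappa$.

Condition on the original signs and on the $e_i$, with $\tau\leq s$. Call the sign of an edge $y$, together with $G(y,y)$ and $G(\Lambda,y)$, the \emph{label} of $y$. There are boundedly many possible labels. They determine the matrix in \eqref{e:dense}, apart from the blocks $G(y_i,y_j)$ with $i\neq j$.

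Take a nontrivial character of the group of admissible arrays $(G(y_i,y_j))_{i<j}$, and multiply it by the indicator of given labels. Its factor for some pair $i<j$ is nontrivial. After extracting a power of $p$, this factor equals $F_C(y_i,y_j)$ for some $\chi$ and $C$ as in Proposition \ref{p:equi}. When the other edges are fixed, the remaining factors form a function of $y_i$ times a function of $y_j$. By \eqref{e:box}, the average of the whole product has modulus at most $\|F_C\|_\square$, which tends to zero in probability. By Fourier inversion, up to an error $o(1)$ in expected total variation, the off-diagonal blocks are uniform and independent of the labels.

We can now apply Proposition \ref{p:compare}. By \cite{FW,CKLPW}, a uniform symmetric admissible matrix of order $2K-\kappa$, with sides of equal size, has cokernel $\widehat V$ with probability tending to $\mu(V)$ as $K\to\infty$, uniformly in $\kappa\leq2s$. Letting $n$ and then $K$ go to infinity, and using \eqref{e:error}, we obtain
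\begin{align*}
\limsup_{n\to\infty}|\bP(\cok_pA\cong V)-\mu(V)|\leq2\limsup_{n\to\infty}\bP(\tau>s).
\end{align*}
By Proposition \ref{p:tight}, the righthand side tends to zero as $s\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26 (2006).
\bibitem{CCCK} C. Carlson, K. Chandrasekaran, H.-C. Chang and A. Kolla. Invertibility and largest eigenvalue of symmetric matrix signings. arXiv:1611.03624.
\bibitem{CKLPW} J. Clancy, N. Kaplan, T. Leake, S. Payne and M. M. Wood. On a Cohen--Lenstra heuristic for Jacobians of random graphs. \emph{J. Algebraic Combin.} 42 (2015).
\bibitem{CEGHR} A. Coja-Oghlan, A. Erg\"ur, P. Gao, S. Hetterich and M. Rolvien. The rank of sparse random matrices. \emph{Proc. SODA} (2020).
\bibitem{Cook} N. A. Cook. On the singularity of adjacency matrices for random regular digraphs. \emph{Probab. Theory Related Fields} 167 (2017).
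\bibitem{CTV} K. Costello, T. Tao and V. Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135 (2006).
\bibitem{FKSS} A. Ferber, M. Kwan, A. Sah and M. Sawhney. Singularity of the $k$-core of a random graph. \emph{Duke Math. J.} 172 (2023).
\bibitem{FW} E. Friedman and L. Washington. On the distribution of divisor class groups of curves over a finite field. In \emph{Th\'eorie des nombres (Quebec, 1987)}, de Gruyter, 1989.
\bibitem{HH} Y. He and J. Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297.
\bibitem{H1} J. Huang. Invertibility of adjacency matrices for random $d$-regular directed graphs. arXiv:1806.01382.
\bibitem{H2} J. Huang. Invertibility of adjacency matrices for random $d$-regular graphs. \emph{Duke Math. J.} 170 (2021).
\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi. On the probability that a random $\pm1$-matrix is singular. \emph{J. Amer. Math. Soc.} 8 (1995).
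\bibitem{KLY} D. Y. Kang, J. Lee and M. Yu. Random $p$-adic matrices with fixed zero entries and the Cohen--Lenstra distribution. Preprint, 2024.
\bibitem{Kom} J. Koml\'os. On the determinant of $(0,1)$ matrices. \emph{Studia Sci. Math. Hungar.} 2 (1967).
\bibitem{Lei} Y. Lei. Singularity of random regular graphs. arXiv:2612.20674.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. \emph{Combinatorica} 8 (1988).
\bibitem{Mes} A. M\'esz\'aros. The distribution of sandpile groups of random regular graphs. \emph{Trans. Amer. Math. Soc.} 373 (2020).
\bibitem{MOP} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. arXiv:1909.06988.
\bibitem{Mon} A. Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommunications} 19 (2008).
\bibitem{NW} H. H. Nguyen and M. M. Wood. Cokernels of adjacency matrices of random $r$-regular graphs. arXiv:1806.10068.
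\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA} (2012).
\bibitem{Raj} I. Rajagopal. Universality for cokernels of partially random integral matrices. arXiv:2607.06952.
\bibitem{Sap} A. A. Sapozhenko. On the number of connected subsets with given cardinality of the boundary in bipartite graphs. \emph{Metody Diskret. Analiz.} 45 (1987).
\bibitem{Tik} K. Tikhomirov. Singularity of random Bernoulli matrices. \emph{Ann. of Math.} 191 (2020).
\bibitem{W1} M. M. Wood. The distribution of sandpile groups of random graphs. \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem{W2} M. M. Wood. Random integral matrices and the Cohen--Lenstra heuristics. \emph{Amer. J. Math.} 141 (2019).
\end{thebibliography}

\end{document}
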